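\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Fp}{\mathbb F_p}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}

\title{A nearly logarithmic bound for integer distance sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a planar set of diameter at most $N$ in which all distances are integers. We prove that if $|S|\ge(\log N)^{1+\varepsilon}$ and $N$ is large, then all but $O(\log\log N)$ points of $S$ lie on one line or circle. In particular, $n$ points in general position with integer distances have diameter at least $\exp(n^{1-o(1)})$. This replaces the unspecified power of $\log N$ in a theorem of Greenfeld, Iliopoulou, and Peluse by any power greater than one. The main ingredient is a Stepanov-type estimate for subsets of $\Fp^2$ in which all squared distances are squares.
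\end{abstract}

\maketitle

\section{Introduction}

A set $S\subset\mathbb R^2$ is an \emph{integer distance set} if the distance between any two of its points is an integer. It is in \emph{general position} if no three of its points are collinear and no four are concyclic. The letter $p$ always denotes an odd prime, and we write
\[
 F=\overline{\mathbb F}_p,\qquad t=\frac{p-1}{2}.
\]

Lines and circles carry arbitrarily large finite integer distance sets, and it is an old problem to decide whether essentially different large examples exist. Anning and Erd\H{o}s~\cite{AE} showed in 1945 that an infinite integer distance set is collinear. Erd\H{o}s later asked how large such a set can be in general position, and Kreisel and Kurz~\cite{KK} found examples with seven points. The expected answer is the following.

\begin{conjecture}\label{conj}
Integer distance sets in general position have bounded size.
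\end{conjecture}

Ascher, Braune, and Turchet~\cite{ABT} deduced this from Lang's conjecture. Unconditional estimates depend on the diameter $N$. Solymosi~\cite{Sol} proved that a noncollinear integer distance set has $O(N)$ points.

The strongest earlier result known to us is due to Greenfeld, Iliopoulou, and Peluse~\cite{GIP}. They proved that either $|S|\ll(\log N)^{O(1)}$, or all but $O((\log\log N)^2)$ points of $S$ lie on a line or circle. Their proof lifts $S$ to a surface of high degree and counts rational points of bounded height, and the exponent of $\log N$ is left unspecified.

We show that any exponent greater than one is admissible.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $\varepsilon>0$, let $N$ be sufficiently large in terms of $\varepsilon$, and let $S$ be an integer distance set of diameter at most $N$. If $|S|\ge(\log N)^{1+\varepsilon}$, then some line or circle contains all but at most $C\log\log N$ points of $S$.
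\end{theorem}

\begin{corollary}\label{cor:main}
An integer distance set of $n$ points in general position has diameter at least $\exp(n^{1-o(1)})$.
\end{corollary}

Both statements are unconditional. They do not prove Conjecture~\ref{conj}, since the bound still grows with $N$.

The proof goes through reduction modulo primes. Modulo $p$, the set $S$ becomes a subset of $\Fp^2$ whose squared distances are squares. We show that if such a set has $n$ points and lies on a curve of degree $\delta$, then either $n^2\le\delta p^{1+o(1)}$ or many of its points are on a line or circle. For a typical set, with $\delta\asymp\sqrt n$, the first alternative reads $n\le p^{2/3+o(1)}$. Hence the points of $S$ must collide modulo almost all primes up to about $n^{3/2}$. An interpolation determinant, as in the two-dimensional larger sieve of Helfgott and Venkatesh~\cite{HV}, permits only $O(\sqrt n\log N)$ such primes. This accounts for the exponent one.

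The estimate modulo $p$ belongs to the form of Stepanov's method developed by Hanson and Petridis~\cite{HP}. The closest earlier argument is Cochrane's recent bound $O(p^{2/5})$ for Paley cliques~\cite{Co}. We take two ideas from it. One is to multiply products of shifted powers by a box of monomials, so that differentiation enlarges their span only slowly. The other is to exclude relations by studying them at their singular points. Cochrane uses two factors and points on a line, whereas we need many factors and points on a plane curve of large degree. We also use a degree count to turn relations among Taylor coefficients into a polynomial identity, as in~\cite{YY,CYY}, and a Wronskian count of the kind found in~\cite{GK}. Apart from Weil's bound and standard facts about curves and primes, everything needed is proved below.

\subsection*{Organization of the paper}
Section~\ref{sec:2} contains the setup and a linear independence result, which is used in Section~\ref{sec:3} to prove the main inequality. Section~\ref{sec:4} applies the inequality to sets with square distances modulo $p$. Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are deduced in Section~\ref{sec:5}.

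\section{Stepanov setup and independence of derivatives}\label{sec:2}

The aim of this section is to show that derivatives of products of shifted powers remain independent on a finite grid. Here and in Section~\ref{sec:3}, fix $0<\gamma<1/10$ and put
\[
 G=p^\gamma,\qquad r=\lceil4/\gamma\rceil.
\]
We assume that $p$ is large in terms of $\gamma$, and implied constants depend only on $\gamma$.

Let $Y\subset F^2$ be an irreducible curve, in coordinates $(u,v)$, whose equation has degree $\Delta\ge1$ in $u$ and degree $g\ge0$ in $v$. Let $B\subset Y$ be a finite set whose points have distinct $v$-coordinates. Let $e_1,e_2$ be positive integers such that
\begin{equation}\label{eq:adm}
 ge_1\le\Delta e_2,\qquad |B|\ge G\Delta e_2,\qquad e_1\le t,\qquad e_2\le p/G^2.
\end{equation}
On the smooth projective model $\widetilde Y$, the pole divisors of $u$ and $v$ have degrees $g$ and $\Delta$. Thus a polynomial of degree at most $i$ in $u$ and $j$ in $v$ either vanishes on $Y$ or has at most $gi+\Delta j$ zeros there.

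Choose disjoint subsets $B_1,\dots,B_r$ of $B$, each of size $\lfloor|B|/r\rfloor$, and put $\Sigma_k=B_1\times\dots\times B_k$. We write $\beta=((u_1,v_1),\dots,(u_k,v_k))$ for an element of $\Sigma_k$.

The ring $F[Y]^{\otimes k}$ is a domain. A \emph{box} in this ring is the span of the monomials in $u_1,v_1,\dots,u_k,v_k$ whose exponents obey given individual upper bounds. If $\cP$ is a box, let $\cP'$ be the box obtained by halving each bound and rounding down. Then
\begin{equation}\label{eq:half}
 \cP'\cdot\cP'\subset\cP,\qquad \dim\cP\le4^k\dim\cP',
\end{equation}
since $\cP$ is the sum of $4^k$ monomial multiples of $\cP'$.

Let $\cQ\subset F[Y]$ be the box with bounds $e_1$ for $u$ and $e_2$ for $v$, and put $q=\dim\cQ$. Counting monomials and poles gives
\begin{equation}\label{eq:q}
 q\le\min\{(e_1+1)(e_2+1),\,2\Delta e_2+1\}.
\end{equation}
For $s=1,2,3$, let $\cQ_s\subset F[Y]^{\otimes r}$ be the box with bounds $se_1$ for each $u_i$ and $se_2$ for each $v_i$. As in \eqref{eq:half}, we have $\dim\cQ_s\ll q^r$.

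\begin{lemma}\label{lem:bezout}
Let $c\in\cQ[T]$ be nonzero of degree $D<p$, and let $\nu>4e_2$ be an integer. The number of $(u,v)\in B$ for which $(T-v)^\nu$ divides $c(T;u,v)$ is $O(\Delta e_2(1+D/\nu))$.
\end{lemma}

\begin{proof}
Put $h=ge_1+\Delta e_2\le2\Delta e_2$. Say that a divisor on $\widetilde Y\times\mathbb P^1$ has type $(h',D')$ if it has degree $h'$ on $\widetilde Y\times\{\mathrm{pt}\}$ and degree $D'$ on $\{\mathrm{pt}\}\times\mathbb P^1$. Divisors of types $(h',D')$ and $(h'',D'')$ have intersection number $h'D''+h''D'$. The polynomial $c$ defines an effective divisor $Z$ of type $(h,D)$. The graph $\Gamma$ of $v$ has type $(\Delta,1)$, and each point to be counted lifts to a point of $\Gamma$.

Let $Z_1$ be the reduced union of those components of $Z$ which are fibers $\{\mathrm{pt}\}\times\mathbb P^1$ or have multiplicity at least $\nu/2$. The multiplicity of $\Gamma$ in $Z$ is at most $h/\Delta<\nu/2$, so $\Gamma\not\subset Z_1$. Hence at most $\Gamma\cdot Z_1\le h+2D\Delta/\nu$ of our points lie on $Z_1$.

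Let $Z_2$ consist of the other components of $Z$, with their multiplicities. They correspond to irreducible factors of $c$ over $F(Y)$, which are separable because $D<p$. A factor of multiplicity $j$ does not divide $\partial_T^jc$. Therefore a generic $F$-linear combination $c^*$ of the $\partial_T^jc$ with $0\le j<\nu/2$ defines a divisor of type $(h,D)$ having no component in common with $Z_2$.

At each remaining point, both $c$ and $c^*$ vanish to order at least $\nu/2$ along the fiber $\{\mathrm{pt}\}\times\mathbb P^1$. Their local intersection number is thus at least $\nu/2$. So at most $4hD/\nu$ points remain.
\end{proof}

Put $\mu=t+1+e_2$, and for $\beta\in\Sigma_k$ let
\[
 K_\beta(T)=\prod_{i=1}^k(T-v_i)^\mu.
\]
Let $\cP\subset F[Y]^{\otimes k}$ be a box and let $R\le2p/G$. We call $(\cP,R)$ \emph{free} if the only relation
\[
 \sum_{j<R}c_j(T;\beta)K_\beta^{(j)}(T)=0\quad\text{for all }\beta\in\Sigma_k,
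 \qquad c_j\in\cP\otimes F(T),
\]
is the one with all $c_j=0$. Equivalently, the matrix $\mathbf M(\cP,R)$ with entries
\[
 Q(\beta)K_\beta^{(j)}(T)\prod_{i=1}^k(T-v_i)^{R-\mu}
\]
has independent columns. Its rows are indexed by $\beta$, and its columns by $j<R$ and by $Q$ in a basis of $\cP$. The entries are polynomials of degree at most $kR$.

\begin{proposition}\label{prop:free}
There is a box $\cP\subset\cQ_1$ with $\dim\cP\gg q^r/e_2$ such that $(\cP,\lfloor p/G\rfloor)$ is free.
\end{proposition}

\begin{proof}
We add one factor at a time. For $k=1$, take $\cP$ to be the span of the $u^i$ with $i\le\min\{e_1,\Delta-1\}$, and take $R=\lfloor G^{1/2}e_2\rfloor$. By \eqref{eq:q}, $\dim\cP\gg q/e_2$. A nontrivial relation would give a nonzero polynomial in $u,v$ over $F(T)$, of degree less than $\Delta$ in $u$, which vanishes on $B_1$. It cannot vanish on $Y$, so $|B_1|\le ge_1+\Delta R$. This contradicts \eqref{eq:adm}.

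Now suppose that $(\cP,R)$ is free with $k<r$ factors, where $\lfloor G^{1/2}e_2\rfloor\le R\le p/G$. Put
\[
 \cS=\cP'\otimes\cQ,\qquad R^+=\min\{\lfloor G^{1/2}R\rfloor,\lfloor p/G\rfloor\}.
\]
We shall prove that $(\cS',R^+)$ is free. This suffices, since $\dim\cS'\gg q\dim\cP$ and the order reaches $\lfloor p/G\rfloor$ by the time $k=r$.

\smallskip
\emph{Step 1: specialization.} Let $R_0=\lfloor R/2\rfloor$, and let $z$ be the $v$-coordinate of a point of $B_{k+1}$. Call an index $i<R_0$ \emph{bad at $z$} if there is a relation
\[
 \sum_{j\le i}Q_j(\beta)K_\beta^{(j)}(z)=0\quad\text{for all }\beta\in\Sigma_k,
 \qquad Q_j\in\cP',\quad Q_i\ne0.
\]
Call $z$ \emph{exceptional} if at least $R_0/2$ indices are bad at $z$. We claim that only $O(1)$ values are exceptional.

At an exceptional $z$, multiplying these relations by $\cP'$ gives at least $\frac12R_0\dim\cP'$ independent relations with coefficients in $\cP$. In each of them substitute
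\[
 K_\beta^{(j)}(z)\equiv\sum_{l<R_0}\frac{(z-T)^l}{l!}K_\beta^{(j+l)}(T)\pmod{(T-z)^{R_0}}.
\]
We obtain polynomial vectors, independent at $T=z$, which $\mathbf M(\cP,R)$ sends to zero modulo $(T-z)^{R_0}$. Here we used that $z$ differs from all the $v_i$. Every maximal minor therefore vanishes at $z$ to order at least $\frac12R_0^2\dim\cP'\gg R^2\dim\cP$. Some maximal minor is nonzero, and its degree is at most $kR^2\dim\cP$. The claim follows.

\smallskip
\emph{Step 2: a relation of small degree.} Suppose that $(\cS',R^+)$ is not free, and view a nontrivial relation as a differential operator $L_0$ in $T$. The operators $Q\partial^jL_0$, with $j<R^+$ and $Q$ in a basis of $\cS'$, are again relations. Their leading coefficients show that they are independent over $F(T)$.

By \eqref{eq:half}, the rank of $\mathbf M(\cS,2R^+)$ is thus at most $(1-\kappa)w$, where $w$ is its number of columns and $\kappa\gg1$. A polynomial vector of degree at most $D$ has $w(D+1)$ coefficients. Requiring a row basis to annihilate it imposes at most $(1-\kappa)w(D+2rR^++1)$ linear conditions over $F$. Hence there is a relation
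\[
 L=\sum_{j\le\Lambda}c_j\partial^j,\qquad c_j\in\cS[T],\quad c_\Lambda\ne0,\quad \Lambda<2R^+,\quad\deg c_j\ll R^+.
\]

\smallskip
\emph{Step 3: the leading coefficient.} Fix $(u,z)\in B_{k+1}$ with $z$ not exceptional, and evaluate the last factor of $\cS$ at this point. With $U=T-z$, write $c_j=\sum_ic_{j,i}U^i$, where $c_{j,i}\in\cP'$. We claim that $c_\Lambda$ vanishes to order at least $R_0/2$ at $U=0$.

We may assume that its order $\omega$ is finite. Writing $(\theta)_j$ for the falling factorial, we have
\[
 L\,U^\theta=\sum_sI_s(\theta)U^{\theta+s},\qquad I_s(\theta)=\sum_jc_{j,j+s}(\theta)_j.
\]
Take the least $s$ with $I_s\ne0$. Then $s\le\omega-\Lambda$, so only indices $j\ge j_0:=\max\{\Lambda-\omega,0\}$ occur in $I_s$. Thus $I_s$ is the product of $(\theta)_{j_0}$ and a nonzero polynomial of degree at most $\omega$.

For $\beta\in\Sigma_k$ we have $L(U^\mu K_\beta)=0$. For $i<R_0$, the coefficient of $U^{\mu+i+s}$ in this identity gives
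\[
 \sum_{j\le i}I_{s+i-j}(\mu+j)\frac{K_\beta^{(j)}(z)}{j!}=0.
\]
Hence $I_s(\mu+i)=0$ unless $i$ is bad at $z$. Also $(\mu+i)_{j_0}\ne0$ in $F$, because $j_0<\mu+i<p$. More than $R_0/2$ indices are not bad, so $\omega\ge R_0/2$, as claimed.

Finally, return to the unspecialized $c_\Lambda$, and apply a linear functional on $\cP'$ which takes it to a nonzero element of $\cQ[T]$. Lemma~\ref{lem:bezout}, with $\nu=\lceil R_0/2\rceil>4e_2$, gives
\[
 |B_{k+1}|\ll\Delta e_2(1+R^+/R)\ll G^{1/2}\Delta e_2.
\]
This contradicts \eqref{eq:adm}.
\end{proof}

\section{The main inequality}\label{sec:3}

We now bring in a second set $A$ and estimate the dimension of one vector space in two ways. A line is \emph{vertical} if its first coordinate is constant, and \emph{horizontal} if its second coordinate is constant.

\begin{proposition}\label{prop:ineq}
Let $Y,B,e_1,e_2$ be as in Section~\ref{sec:2}. Let $A\subset F^2$ consist of $\alpha$ points with distinct second coordinates, where $G\le\alpha\le p/(Ge_2)$. Suppose that all $(x,y)\in A$ and $(u,v)\in B$ satisfy $x\ne u$, and that
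\begin{equation}\label{eq:res}
 (x-u)^t(y-v)^t=1\quad\text{whenever }y\ne v.
\end{equation}
Then
\begin{equation}\label{eq:plane}
 \alpha^2\ll\frac{p^2}{e_1e_2}.
\end{equation}
If $A$ lies on a curve of degree $\delta<p$ containing no horizontal line, then also
\begin{equation}\label{eq:curve}
 \alpha^2\ll\delta p\left(\frac{\alpha}{e_1}+\frac1{e_2}\right).
\end{equation}
\end{proposition}

The condition on $\alpha$ implies the last inequality in \eqref{eq:adm}, so that inequality need not be checked separately in applications.

\begin{proof}
Put $J=\lfloor\alpha e_2/(4r)\rfloor$, so that $e_2\le J\le p/G$. Let $\Omega=\Sigma_r\times\{0,\dots,J\}$. Define a polynomial $P(x,y)$ with values in $F^\Omega$ by
\[
 P_{\beta,\ell}(x,y)=y^\ell\prod_{i=1}^r(x-u_i)^t(y-v_i)^{t+J}.
\]
It has degree less than $rp$ in each variable. The boxes $\cQ_s$ act on $F^\Omega$ by pointwise multiplication. Let
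\[
 \cW=\operatorname{span}\{Q\,\partial_y^jP(a):Q\in\cQ_2,\ a\in A,\ 0\le j<2J\}\subset F^\Omega.
\]

\smallskip
\emph{Step 1: a polynomial identity.} For $m<J$, let $\rho_m(z)$ be the vector whose $(\beta,\ell)$-coordinate is the coefficient of $Z^m$ in
\[
 (z+Z)^\ell\prod_{i=1}^r(z-v_i)^{J+e_2}\left(1+\frac{Z}{z-v_i}\right)^{t+J}.
\]
This is a polynomial in $z$ of degree at most $3rJ<\alpha e_2$. We claim that
\begin{equation}\label{eq:transfer}
 Q\rho_m\in\cW[z]\qquad(Q\in\cQ_1,\ m<J).
\end{equation}

Fix $(x,y)\in A$. Modulo $H^{e_2}$, the series
\[
 E(H)=\prod_{i=1}^r(y-v_i)^{e_2}\left(1+\frac H{y-v_i}\right)^{e_2-t}
\]
has coefficients in $\cQ_1$, each divisible by $\prod_i(y-v_i)$. We have
\[
 \sum_{m<J}\rho_m(y+H)Z^m\equiv E(H)\,P(x,y+H+Z)\pmod{(H^{e_2},Z^J)}.
\]
In a coordinate where $y\ne v_i$ for all $i$, this follows from \eqref{eq:res}. In any other coordinate both sides vanish, since $(z-v_i)^{e_2}$ divides that coordinate of $\rho_m$.

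Consequently, the image of $Q\rho_m$ in $(F^\Omega/\cW)[z]$ vanishes to order at least $e_2$ at $z=y$. There are $\alpha$ such values of $y$, and the degree is less than $\alpha e_2$. This proves \eqref{eq:transfer}.

\smallskip
\emph{Step 2: the lower bound.} Take $\cP$ from Proposition~\ref{prop:free}. Choose $z\ne0$, different from the $v$-coordinates of $B$, at which $\mathbf M(\cP,\lfloor p/G\rfloor)$ has independent columns. Apply \eqref{eq:transfer} to the expansion of $\rho_m(z+H)$, and make the linear substitution $V=H+Z$. It follows that, for $Q\in\cP$, all coefficients of total degree less than $J$ in
\[
 Q(\beta)(z+V)^\ell\prod_{i=1}^r(z-v_i)^{J+e_2}
 \left(1+\frac V{z-v_i}\right)^{t+J}\left(1+\frac H{z-v_i}\right)^{e_2-t}
\]
belong to $\cW$.

Note that $e_2-t\equiv\mu\pmod p$. After each coordinate is rescaled by a fixed nonzero number, the coefficient of $V^mH^j$ is therefore
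\[
 Q(\beta)\,\phi_m(\beta,\ell)\,K_\beta^{(j)}(z)/j!,
\]
where $\phi_m$ is a polynomial in $\ell$ of degree $m$ with leading coefficient $z^{-m}/m!$.

These vectors are independent as $Q$ runs through a basis of $\cP$ and $m,j<J/2$. Indeed, $\ell$ takes $J+1$ distinct values in $F$, so a dependence would hold identically in $\ell$. The coefficient of the highest power of $\ell$ would then contradict the choice of $z$. Thus
\begin{equation}\label{eq:lower}
 \dim\cW\gg J^2q^r/e_2\gg\alpha^2e_2q^r.
\end{equation}

\smallskip
\emph{Step 3: local upper bounds.} For $y_0\ne0$ and an integer $I\ge1$, let $\cW(x_0,y_0;I)$ be spanned by the $\cQ_2$-multiples of the coefficients of $X^iV^j$ in $P(x_0+X,y_0+V)$, for $i<Ie_1$ and $j<e_2$. We claim that
\begin{equation}\label{eq:local}
 \dim\cW(x_0,y_0;I)\ll Ie_2q^r.
\end{equation}
For $I=1$, each generator is the fixed vector
\[
 y_0^\ell\prod_{i=1}^r(x_0-u_i)^{t-e_1}(y_0-v_i)^{t+J-e_2}
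\]
multiplied by a polynomial in $\ell$ of degree less than $e_2$ with coefficients in $\cQ_3$. This gives the claim in that case.

For general $I$, take the coefficients of the remainder of $P$ modulo $\prod_{i=1}^I(x-x_i)^{e_1}$ and $(y-y_0)^{e_2}$, and multiply them by $\cQ_2$. If the $x_i$ are distinct, the resulting span is $\sum_i\cW(x_i,y_0;1)$. The coefficients depend polynomially on the $x_i$, so the dimension cannot increase when all the $x_i$ are specialized to $x_0$. This proves \eqref{eq:local}.

\smallskip
\emph{Step 4: global upper bounds.} Take $I=\lceil rp/e_1\rceil$, any $x_0$, and $\lceil rp/e_2\rceil$ distinct nonzero values of $y_0$. By Hermite interpolation, the sum of the corresponding spaces $\cW(x_0,y_0;I)$ contains $\cW$. Comparing \eqref{eq:lower} with \eqref{eq:local} gives \eqref{eq:plane}.

For \eqref{eq:curve}, take $I=\lceil3J/e_1\rceil$. On each irreducible component $f=0$ of the given curve, choose $\lceil2rp\deg f/e_2\rceil$ points $(x_0,y_0)$ at which $y_0\ne0$ and $\partial_xf\ne0$. This is possible because the component is not horizontal and has degree less than $p$. In total we have chosen $O(\delta p/e_2)$ points.

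Let $\lambda$ be a linear functional annihilating all the corresponding spaces $\cW(x_0,y_0;I)$. For $Q\in\cQ_2$, put $\Phi=\lambda(QP)$, a polynomial of total degree less than $2rp$. At a point chosen on $f=0$, the functions $f$ and $y-y_0$ are local parameters, and locally
\[
 \Phi\in\bigl((x-x_0)^{3J},(y-y_0)^{e_2}\bigr)\subset\bigl(f^{2J},(y-y_0)^{e_2}\bigr).
\]
Suppose that $\Phi=f^k\Phi_1$ with $k<2J$ and $f\nmid\Phi_1$. Then $\Phi_1$ vanishes to order at least $e_2$ along $f=0$ at each chosen point, contrary to B\'ezout's theorem.

So $f^{2J}\mid\Phi$ for every component, and $\Phi$ vanishes to order at least $2J$ on $A$. Hence $\lambda$ annihilates $\cW$. By \eqref{eq:local},
\[
 \dim\cW\ll\frac{\delta p}{e_2}\left(\frac J{e_1}+1\right)e_2q^r.
\]
Together with \eqref{eq:lower}, this proves \eqref{eq:curve}.
\end{proof}

We record one special case. Suppose that $B$ lies on a vertical line, and that $A$ avoids this line, has distinct second coordinates, and satisfies \eqref{eq:res}. Here $\Delta=1$ and $g=0$, so we may take $e_1=t$ and $e_2=\lfloor|B|/G\rfloor$. Then \eqref{eq:plane} gives
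\begin{equation}\label{eq:line}
 |A|^2|B|\ll Gp,\qquad\text{provided that }|A|,|B|\ge G\text{ and }|A||B|\le p.
\end{equation}

\section{Square distances modulo $p$}\label{sec:4}

This section has two parts. The main inequality first produces a curve of small degree containing many points of a set with square distances. Weil's bound then identifies the curve.

\begin{proposition}\label{prop:rich}
Let $0<\eta<1/2$, and let $p$ be large in terms of $\eta$. Let $S\subset F^2$ be a set of $n\le p$ points such that
\[
 \bigl((x-x')(y-y')\bigr)^t\in\{0,1\}\qquad\text{for all }(x,y),(x',y')\in S.
\]
Suppose that $S$ lies on a curve $X$ of degree $\delta$, where $n^2\ge\delta p^{1+\eta}$. Then some irreducible curve of degree at most $p^\eta$ contains at least $np^{-\eta}$ points of $S$.
\end{proposition}

\begin{proof}
Suppose not, and take $\gamma=\eta/10$, so that $p^\eta=G^{10}$. We have $n\ge\sqrt p$. Any $n$ points lie on a curve of degree at most $2\sqrt n$, so we may assume that $\delta\le2\sqrt n$. The hypotheses are symmetric in $x$ and $y$.

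\smallskip
\emph{Step 1: repeated coordinates.} A horizontal or vertical line with more than $\delta$ points of $S$ is a component of $X$, so there are at most $\delta$ such lines. Suppose that together they contain more than $n/2$ points. We may assume that the vertical ones contain more than $n/4$. No line contains $n/8$ points, so two vertical lines each contain at least $n/(8\delta)$.

Apply \eqref{eq:line} to $m=\lfloor\min\{n/(8\delta),\sqrt p\}\rfloor$ points from each of them. It gives $m^3\ll Gp$. This is impossible, since $(n/\delta)^3\ge n^2/(4\delta)\ge G^{10}p/4$.

Deleting the points on these lines therefore leaves a set $S_0$ of at least $n/2$ points. Let $m\le\delta$ now denote the largest number of points of $S_0$ on a horizontal or vertical line, and assume that it is attained on a vertical line. Off that line, $S_0$ has at least $\lfloor n/(4m)\rfloor\ge G$ points with distinct second coordinates. If $m\ge G$, then \eqref{eq:line} gives $n^2/\delta\le n^2/m\ll Gp$, again a contradiction.

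Hence $m<G$. A greedy choice now gives $S_1\subset S_0$ of size $n_1\ge n/(4G)$ in which no two points share a first or a second coordinate.

\smallskip
\emph{Step 2: the auxiliary curve.} Put $g_0=\lceil G^2\rceil$. By counting coefficients, some nonzero polynomial of degree at most $n_1/g_0$ in $u$ and at most $g_0$ in $v$ vanishes on $S_1$. By averaging, one of its irreducible components $Y$, with degrees $\Delta$ in $u$ and $g$ in $v$, satisfies
\[
 |S_1\cap Y|\ge\frac12\left(g_0\Delta+\frac{n_1g}{g_0}\right).
\]
The right-hand side exceeds $1$, so $Y$ is neither horizontal nor vertical. Thus $\Delta,g\ge1$, and $|S_1\cap Y|\ge np^{-\eta}$. Our assumption forces $\deg Y>G^{10}$, whence $\Delta\gg G^{10}$.

Let $B$ consist of $\lfloor|S_1\cap Y|/2\rfloor$ points of $S_1\cap Y$, and set
\[
 e_2=\left\lfloor\frac{|B|}{G\Delta}\right\rfloor,\qquad e_1=\left\lfloor\frac{\Delta e_2}{g}\right\rfloor.
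\]
These are positive integers satisfying \eqref{eq:adm}, and
\begin{equation}\label{eq:e}
 e_1\gg n_1/G^3,\qquad e_1/e_2\gg G^8.
\end{equation}

\smallskip
\emph{Step 3: the contradiction.} At most $\delta$ points of $S_1$ lie on horizontal components of $X$. So we can choose $A\subset S_1\setminus B$, avoiding those components, of size
\[
 \alpha=\min\{\lfloor n_1/4\rfloor,\lfloor p/(Ge_2)\rfloor\}.
\]
Since $p/(Ge_2)\ge\Delta$, we have $\alpha\ge G$, and Proposition~\ref{prop:ineq} applies.

If $\alpha=\lfloor p/(Ge_2)\rfloor$, then \eqref{eq:plane} gives $e_1\ll G^2e_2$, contrary to \eqref{eq:e}. If $\alpha=\lfloor n_1/4\rfloor$, then \eqref{eq:curve} and \eqref{eq:e} give $n_1^2\ll G^3\delta p$. Hence $n^2\ll G^5\delta p$, contrary to $n^2\ge G^{10}\delta p$.
\end{proof}

Let $D$ be an integer not divisible by $p$, and put $\mathsf q(a,b)=a^2+Db^2$. We regard $\Fp^2$ as a subset of $F^2$ through the coordinates
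\[
 x=a+b\sqrt{-D},\qquad y=a-b\sqrt{-D},
\]
in which $\mathsf q=xy$. We say that $S\subset\Fp^2$ has \emph{square distances} if $\mathsf q(P-P')$ is a square in $\Fp$, possibly zero, for all $P,P'\in S$. Such a set satisfies the residue condition of Proposition~\ref{prop:rich}.

We use Weil's bound in the following form~\cite{Pe}. Let $\chi$ be the quadratic character of $\Fp$. Let $f$ be an $\Fp$-rational function on a smooth, projective, geometrically irreducible curve of genus $\mathsf g$ over $\Fp$. If $f$ is not a square over $F$ and has $k$ distinct zeros and poles, then
\[
 \Bigl|\sum_P\chi(f(P))\Bigr|\le(2\mathsf g-2+k)\sqrt p,
\]
where $P$ runs through the rational points that are neither zeros nor poles.

\begin{lemma}\label{lem:weil}
There is an absolute constant $C_0$ with the following property. Let $S\subset\Fp^2$ have square distances, and let $X\subset F^2$ be an irreducible curve of degree $\delta$ containing $m\ge C_0\delta^2\sqrt p\log p$ points of $S$. Then the equation of $X$ has degree at most one in each of $x$ and $y$. If both degrees equal one, the points of $S\setminus X$ have at most $C_0\log p$ distinct $x$-coordinates.
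\end{lemma}

\begin{proof}
We may assume that $X$ is neither horizontal nor vertical. Since $m\le\delta p$, we have $\delta<\sqrt p$. Since $m>\delta^2$, B\'ezout's theorem shows that $X$ is defined over $\Fp$ in the coordinates $a,b$.

For $P=(u,v)\in S$, the function $f_P=(x-u)(y-v)$ on $X$ is defined over $\Fp$ and has at most $2\delta$ zeros. Call $P$ \emph{transverse} if the line $x=u$ meets $X$ transversally at a smooth point other than $P$. In that case $f_P$ has a simple zero at this point.

Put $s=\lceil\log_2p\rceil$, and suppose that the transverse points have more than $2\delta s$ distinct $x$-coordinates. We can then choose $P_1,\dots,P_s$ successively so that each $f_{P_i}$ has a simple zero at which none of the earlier functions vanishes. No nonempty product of the $f_{P_i}$ is a square over $F$.

All but $O(\delta^2+\delta s)$ points of $S\cap X$ are smooth and have $\chi(f_{P_i})=1$ for every $i$. Summing $2^{-s}\prod_i(1+\chi(f_{P_i}))$ over the smooth model of $X$ and applying Weil's bound gives
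\[
 m\ll2^{-s}p+(\delta^2+\delta s)\sqrt p.
\]
This is false for large $C_0$. So the transverse points have at most $2\delta s$ distinct $x$-coordinates.

Suppose that the equation of $X$ has degree at least two in $y$. Then $P=(u,v)$ is transverse unless $u$ is one of the $O(\delta^2)$ roots of its leading coefficient or discriminant with respect to $y$. But $S\cap X$ has at least $m/\delta$ distinct $x$-coordinates. This gives $m\ll\delta^3+\delta^2s$, a contradiction. The degree in $x$ is treated in the same way.

If both degrees are one, then $X$ is the graph of a fractional linear map. Every point of $S\setminus X$ is transverse, except possibly for one value of $u$. The last assertion follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and the general position case}\label{sec:5}

We apply the results of Section~\ref{sec:4} in two ranges of primes. The first range produces a line or circle with many points of $S$. The second, used as in Gallagher's larger sieve~\cite{Ga}, bounds the number of points off it.

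\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\varepsilon<1/10$. Write $L=\log N$ and $\eta=\varepsilon/100$.

We begin with a standard normalization. Place two points of $S$ at $(0,0)$ and $(k,0)$, where $1\le k\le N$. For $(\xi,\zeta),(\xi',\zeta')\in S$, integrality of the distances gives $2k\xi\in\mathbb Z$, $(2k\zeta)^2\in\mathbb Z$ and $\zeta\zeta'\in\mathbb Q$. Hence there is a squarefree integer $1\le D\le4N^4$ such that every point of $S$ has the form $(a,b\sqrt D)/(2k)$, with integers $|a|,|b|\le2N^2$.

We identify such a point with $(a,b)$. Then $\mathsf q(P-P')$ is a perfect square for all $P,P'\in S$, so the reduction of $S$ modulo any $p\nmid2D$ has square distances.

To four points of $S$ attach the determinant with rows $(1,a,b,\mathsf q(a,b))$. It is an integer of size $N^{O(1)}$, and it vanishes exactly when the four points lie on a line or circle.

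\smallskip
\emph{Step 1: an interpolation determinant.} Choose $M=\lceil L^{1+\varepsilon}\rceil$ points of $S$. They lie on a complex curve of degree at most $2\sqrt M$. For each irreducible component, consider the number of chosen points on it divided by its degree. The components for which this ratio is below $\sqrt M/4$ contain at most $M/2$ of the points.

Group the other components dyadically. We obtain an integer $d\gg\sqrt M$ and a reduced curve $X$ of degree $\delta\le2\sqrt M$ such that every component of $X$ has ratio in $(d,2d]$, and $d\delta\gg M/\log M$.

By B\'ezout's theorem, a polynomial of degree at most $d$ which vanishes at the chosen points on $X$ vanishes on $X$. The monomials of degree at most $d$, evaluated at these points, therefore have rank $n\asymp d\delta$. Choose a set $S_*\subset S\cap X$ of $n$ of these points, and $n$ of the monomials, whose evaluation determinant $\Theta\in\mathbb Z$ is nonzero. We have
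\[
 M/\log M\ll n\le M,\qquad \sqrt n\ll d\ll n,\qquad \log|\Theta|\ll ndL.
\]
The points of $S_*$ are rational, so some primitive integer polynomial of degree at most $\delta$ vanishes on them. Every reduction of $S_*$ thus lies on a curve of degree at most $\delta$.

\smallskip
\emph{Step 2: a line or circle with many points.} Put $Q=ndL^{-\varepsilon/4}$ and consider the primes $p\in[Q,2Q]$. They satisfy $L^{3/2}\le p\le L^3$, and in particular $p\ge n$.

If $S_*$ occupies at most $n/2$ residue classes modulo $p$, then row subtraction shows that $p^{\lceil n/2\rceil}$ divides $\Theta$. This happens for $O(dL/\log Q)=o(Q/\log Q)$ primes. Only $O(L)$ primes divide $2D$. So $\gg Q/\log Q$ primes remain.

For each of them, the reduction of $S_*$ has more than $n/2$ points. As $n^2/\delta\gg pL^{\varepsilon/4}$, Proposition~\ref{prop:rich} gives an irreducible curve of degree at most $p^\eta$ containing at least $np^{-\eta}/2$ of them. Moreover,
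\[
 n\gg\sqrt p\,L^{\varepsilon/8},\qquad p^{3\eta}\le L^{9\varepsilon/100},
\]
so Lemma~\ref{lem:weil} applies. The equation of the curve is a linear combination of $1,x,y,xy$, or equivalently of $1,a,b,\mathsf q$. Consequently, $p$ divides the determinants of $\gg n^4L^{-12\eta}$ quadruples of distinct points of $S_*$.

A quadruple with nonzero determinant is counted for only $O(L)$ primes, whereas
\[
 \frac{QL^{-12\eta}}{L\log Q}\longrightarrow\infty.
\]
Hence $\gg n^4L^{-12\eta}$ quadruples have determinant zero. Some triple belongs to $\gg nL^{-12\eta}$ of them. The line or circle $\mathcal C$ through this triple contains at least
\[
 m=\lceil L^{1+\varepsilon/2}\rceil
\]
points of $S$.

\smallskip
\emph{Step 3: the remaining points.} Fix $m$ points of $S\cap\mathcal C$. Suppose that $S\setminus\mathcal C$ contains $s=\lceil4C_0\log L\rceil$ points $P_1,\dots,P_s$. The curve $\mathcal C$ has an equation
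\[
 f=c_0\mathsf q(a,b)+c_1a+c_2b+c_3=0
\]
with integer coefficients of size $N^{O(1)}$. Since $\mathcal C$ is a line or a circle of positive radius, the integer $\kappa=Dc_1^2+c_2^2-4Dc_0c_3$ is nonzero. For $p\nmid2D\kappa$, the reduction of $f$ is irreducible over $F$ and has degree one in each of $x$ and $y$.

Put $Q'=L^{2+3\varepsilon/4}$ and consider the primes $p\in[Q',2Q']$. Only $O(s^2L)$ of them divide the nonzero integer
\[
 2D\kappa\prod_if(P_i)\prod_{i<j}\mathsf q(P_i-P_j).
\]
If the $m$ fixed points occupy at most $m/2$ classes modulo $p$, then $p$ divides $\mathsf q(P-P')$ for at least $m/2$ pairs of them. Each pair accounts for $O(L)$ primes, so this happens for $O(mL)$ primes.

Both counts are $o(Q'/\log Q')$, so some prime $p$ avoids both conditions. Modulo this prime, the curve $f=0$ contains more than $m/2\ge4C_0\sqrt p\log p$ points of the reduction of $S$. The points $P_1,\dots,P_s$ lie off the curve, and their $x$-coordinates are distinct because $p\nmid\mathsf q(P_i-P_j)$. Lemma~\ref{lem:weil} gives $s\le C_0\log p\le3C_0\log L$, a contradiction.

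Therefore $|S\setminus\mathcal C|\le4C_0\log\log N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $N$ be the diameter. The points are at distance at least one from each other, so $N\to\infty$ as $n\to\infty$. Fix $\varepsilon>0$. If $n$ is large and $n\ge(\log N)^{1+\varepsilon}$, then Theorem~\ref{thm:main} puts at least four of the points on a line or circle, which general position excludes. Hence $\log N>n^{1/(1+\varepsilon)}$ for all large $n$.
\end{proof}

\end{document}
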